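\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
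\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}

\title[Period Integrals and Multiplicities]{Period Integrals and Multiplicities for Real and Complex Reductive Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E45; Secondary 22E46, 22E41, 43A85}
\keywords{period integral, branching law, Schwartz distribution, Gelfand pair, Thom form}

\begin{document}
\begin{abstract}
Let $H$ be a reductive subgroup of an arbitrary Lie group. We prove that every continuous $H$-invariant functional on the smooth vectors of a unitary representation is a limit of period integrals, provided that the matrix coefficients are integrable over $H$ with an exponential margin. The radical of the period form consists exactly of coboundaries, and all higher homology vanishes. The proof quantizes a Thom form along the gradient of the Kempf--Ness function. It uses no classification and no sphericity.
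For every real or complex reductive pair without a common noncompact factor, it follows that the smooth and unitary branching multiplicities of a tempered representation agree along every tempered series. We also prove a strong density principle for orbital integrals. In particular, a strongly tempered pair has the Gelfand--Kazhdan property if and only if almost every double coset is symmetric. Finally, the full theta lift of a tempered representation of the smaller member of a real dual pair is irreducible or zero.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $G$ be a Lie group, let $H$ be a reductive subgroup, and let $E$ be the space of smooth vectors of a unitary representation $\pi$ of $G$. The multiplicity problem is to determine the space $\Hom_H(E,\C)$ of continuous invariant functionals. When it converges, the period form
\begin{equation}\label{eq:period}
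 \cP(v,u)=\int_H\langle\pi(h)v,u\rangle\,dh\qquad(u,v\in E)
\end{equation}
supplies the functionals $\cP(\,\cdot\,,u)$. If $E$ is a space of Schwartz functions, these are superpositions of generic orbital integrals. The difficulty is to show that nothing else occurs.

This difficulty is the main step in the multiplicity-one theorems for classical groups \cite{AGRS,AGgl,SZ}. It is also the main step in the proofs of van Dijk's conjecture for complex symmetric spaces by Li--Xiao--Yu \cite{LXY} and Ge \cite{Ge}, and in Ge's subsequent work on two $p$-adic spherical pairs \cite{Ge2}. In each case the generic orbits are symmetric, and distributions on the singular orbits must be controlled by calculations particular to the pair. Aizenbud, Gourevitch, Rallis, and Schiffmann \cite{AGRS} point out that their proof does not explain the symmetry, and suggest that generic orbital integrals should be dense among invariant distributions. The same density principle appears in relative trace formulas; see \cite{Zhang} and \cite[Conjecture~5.16]{RSZ}. Its model is the adjoint action, treated over $\R$ by Bouaziz \cite{Bou}.

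On the spectral side, Waldspurger \cite{Wal} and Beuzart-Plessis \cite{BP} proved that \eqref{eq:period} detects the distinguished tempered representations of Gan--Gross--Prasad pairs, for $p$-adic orthogonal groups and for unitary groups respectively. Sakellaridis and Venkatesh \cite[\S6.4]{SV} obtained a result of this kind for strongly tempered wavefront spherical varieties over $p$-adic fields. For a general real reductive pair, Frahm \cite{Frahm} showed that the unitary branching multiplicity is almost everywhere at most the smooth one. Prasad \cite{Prasad} conjectured the vanishing of higher extension groups in Gan--Gross--Prasad branching, and Chan--Savin \cite{ChS} proved it for $p$-adic general linear groups.

We show that over $\R$ and $\C$ convergence alone answers these questions. Let $H$ be a finite cover of an open subgroup of a real reductive group, with Cartan decomposition $H=K\exp\fs$. Suppose that $H$ is closed in $G$. We call $H$ \emph{reductive in $G$} if $\fg$ has a $K$-invariant inner product for which $\ad Z$ is symmetric for all $Z\in\fs$. By Mostow's theorem this holds whenever the action of $H$ on $\fg$ is algebraic. The group $G$ need not be reductive. Fix a $K$-invariant Euclidean norm on $\fs$ with $\|\ad Z\|\le|Z|$, and put $r(ke^Z)=|Z|$. Write $\|v\|_k$ for the Sobolev norm of order $k$ on $E$ defined by $\fg$.

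\begin{definition}\label{def:integrable}
The representation $\pi$ is \emph{$H$-integrable} if there are an even integer $k_0\ge0$, a number $\delta>0$, and a continuous $K$-bi-invariant function $\Xi\ge0$ on $H$ such that
\begin{equation}\label{eq:integrable}
 |\langle\pi(h)v,u\rangle|\le\Xi(h)\|v\|_{k_0}\|u\|_{k_0}\quad(u,v\in E),
 \qquad \int_H\Xi(h)e^{\delta r(h)}\,dh<\infty.
\end{equation}
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
Let $H$ be reductive in a Lie group $G$, and let $E$ be the space of smooth vectors of an $H$-integrable unitary representation $\pi$ of $G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\ell\in\Hom_H(E,\C)$ there is a sequence $u_i\in E$ with $\ell(v)=\lim_i\cP(v,u_i)$ for all $v\in E$. Consequently
\[
 \dim\Hom_H(E,\C)=\rk\cP\quad\text{in }\{0,1,2,\ldots,\infty\}.
\]
\item One has $\cP(v,E)=0$ if and only if $v$ is a finite sum of vectors $\pi(Y)w$ and $\pi(h)w-w$, with $Y\in\fh$, $h\in H$, and $w\in E$.
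\item One has $H_j(H,E)=0$ for every $j>0$.
\end{enumerate}
\end{theorem}

No closure is taken in (ii), so the coinvariants are Hausdorff. The representation need not be irreducible, and the multiplicity need not be finite.

\subsection{Tempered branching laws}
The first application concerns restriction to an arbitrary reductive subgroup. Its hypothesis holds, for example, whenever $\fg$ is simple and $\fh\ne\fg$.

\begin{theorem}[Smooth and unitary multiplicities]\label{thm:branching}
Let $H\subset G$ be Zariski-connected real reductive groups, and suppose that $H$ acts on $\fg/\fh$ with compact kernel. Let $\pi$ be an irreducible tempered representation of $G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every tempered unitary representation $\sigma$ of $H$ of finite length, $\dim\Hom_H(\pi^\infty,\sigma^\infty)$ is the rank of the form
\begin{equation}\label{eq:II}
 \cP_\sigma(v\otimes\bar a,u\otimes\bar b)
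 =\int_H\langle\pi(h)v,u\rangle\overline{\langle\sigma(h)a,b\rangle}\,dh,
\end{equation}
and $H_j(H,\pi^\infty\widehat\otimes\bar\sigma^\infty)=0$ for $j>0$.
\item Let $P=M_PA_PN_P$ be a cuspidal parabolic subgroup of $H$, let $\tau$ be a discrete series representation of $M_P$, and put $\sigma_\nu=\Ind_P^H(\tau\otimes e^\nu)$ for $\nu\in i\mathfrak a_P^*$. Then
\[
 \dim\Hom_H(\pi^\infty,\sigma_\nu^\infty)
\]
is independent of $\nu$. For almost every $\nu$ it equals the multiplicity of $\sigma_\nu$ in the direct integral decomposition of $\pi|_H$ with respect to Plancherel measure.
\end{enumerate}
\end{theorem}

In particular, a discrete series representation of $H$ is a quotient of $\pi^\infty$ exactly when it is a Hilbert direct summand of $\pi|_H$, and the two multiplicities are equal.

\subsection{Invariant distributions}
For an algebraic representation $V$ of $H$ and $Z\in\fs$, let $\lambda_i$ be the eigenvalues of $Z$ on $V$. As in Benoist--Kobayashi \cite{BK}, put
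\[
 \rho_V(Z)=\tfrac12\sum_i|\lambda_i|.
\]
Strict inequalities between such functions are understood on $\fs\setminus\{0\}$. We call a reductive pair $H\subset G$ \emph{strongly tempered} if $\rho_\fg>2\rho_\fh$. Under the hypothesis of Theorem~\ref{thm:branching}, the diagonal pair $H\subset G\times H$ is always strongly tempered.

\begin{theorem}[Density principle]\label{thm:density}
Let $H$ be a real reductive group, and let $Y$ be one of the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A real algebraic representation of $H$ with $\rho_Y>\rho_\fh$.
\item A quotient $G/H'$, where $H\subset G$ is strongly tempered, $H'\subset G$ is reductive, and $L^2(G/H')$ is tempered.
\end{enumerate}
Let $\pi$ be the unitary action of $H$ on $L^2(Y)$, twisted by any unitary character. For $f\in\cS(Y)$ the orbital integral
\[
 O_f(y)=\int_H(\pi(h)f)(y)\,dh
\]
converges absolutely almost everywhere. It vanishes almost everywhere if and only if $f$ is a finite sum of functions $\pi(X)f'$ and $\pi(h)f'-f'$, with $X\in\fh$, $h\in H$, and $f'\in\cS(Y)$. Every $\pi$-invariant Schwartz distribution is a pointwise limit of distributions $f\mapsto\int_Y O_f\,\varphi$ with $\varphi\in\cS(Y)$.
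\end{theorem}

\begin{corollary}[Gelfand--Kazhdan criterion]\label{cor:GK}
Let $H\subset G$ be strongly tempered, and let $\iota$ be an algebraic anti-involution of $G$ preserving $H$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $H$-bi-invariant Schwartz distribution on $G$ is fixed by $\iota$.
\item One has $\iota(g)\in HgH$ for almost every $g\in G$.
\end{enumerate}
If they hold, then $\dim\Hom_H(F,\C)\dim\Hom_H(F^\vee,\C)\le1$ for every irreducible Casselman--Wallach representation $F$ of $G$, tempered or not.
\end{corollary}

Thus the singular double cosets of a strongly tempered pair never have to be examined. The corollary does not contain the theorems of \cite{Ge,LXY}, since many symmetric pairs are not strongly tempered. Appendix~\ref{app:boundary} shows that our conclusions can fail on the boundary of the convergent range.

\subsection{Theta lifts}
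Let $(H,H')$ be a reductive dual pair in the real symplectic group $\Sp(W)$, and let $\omega$ be the Weil representation. For an irreducible genuine unitary representation $\sigma$ of the metaplectic cover $\widetilde H$, put $\Theta_j(\sigma)=H_j(\widetilde H,\omega^\infty\widehat\otimes\bar\sigma^\infty)$. The maximal Hausdorff quotient of $\Theta_0(\sigma)$ is the full smooth theta lift.

\begin{corollary}\label{cor:theta}
Suppose that $\rho_W>\rho_\fh$ and that $\sigma$ is tempered. Then $\Theta_j(\sigma)=0$ for $j>0$. The space $\Theta_0(\sigma)$ is Hausdorff, and it is either zero or irreducible and unitarizable.
\end{corollary}

The inequality says that $H$ is the smaller member. It holds for $(\Sp_{2n}(\R),\mathrm O(p,q))$ with $p+q>2n$, for $(\mathrm O(p,q),\Sp_{2n}(\R))$ with $2n\ge p+q-1$, and for $(\mathrm U(p,q),\mathrm U(p',q'))$ with $p'+q'\ge p+q$. Loke and Ma \cite{LM} proved irreducibility for unitary representations in the narrower stable range.

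\subsection{Outline of the argument}
A point $\xi\in\fg^*$ defines the Kempf--Ness function $hK\mapsto\log(1+|h^{-1}\xi|^2)$ on $H/K$; compare \cite{KN}. Pulling back a Thom form by its gradient gives a symbol $a(\xi)$ of order zero. We prove the reproducing formula
\begin{equation}\label{eq:reproducing}
 \ell(v)=\int_H\ell\bigl(\Op(a)\pi(h)^{-1}v\bigr)\,dh
\end{equation}
by deforming the gradient to the radial vector field. The transgression is supported where the gradient has little outward component. There $\xi$ is detected by elements of $\fg$ that $\Ad(h)$ hardly expands. We can therefore move derivatives from $\ell$ to $v$ at a cost which the margin $e^{\delta r}$ absorbs. Letting the base point vary contracts the higher cohomology.

The model for \eqref{eq:reproducing} is the Euler--Poincar\'e formalism on the Bruhat--Tits building, due to Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MS}, together with Meyer's use of it for tempered representations \cite{Meyer}. The map $\Op$ is a variant of the calculus of Nelson--Venkatesh \cite{NV}, with an invariant cutoff that makes it exactly equivariant. The Thom form is that of Mathai--Quillen \cite{MQ}. Closed forms on $H/K$ with values in test functions go back to Kudla--Millson \cite{KM}; see also \cite{MSY}. Ge's Gaussian lifting \cite{Ge} likewise studies invariant distributions in phase space. It requires a vanishing statement modulo the moment ideal, whereas our input is the estimate \eqref{eq:integrable}.

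\subsection{Conventions}\label{sec:conventions}
A real reductive group is the group of real points of a reductive algebraic group over $\R$, and its reductive subgroups are algebraic. Complex groups are included by restriction of scalars. All $\Hom$ spaces consist of continuous maps, $E'$ is the continuous dual of $E$, and $\cS$ denotes Schwartz functions.

Fix a basis $Y_1,\ldots,Y_n$ of $\fg$. For a word $I$ in the indices, $Y_I$ is the corresponding monomial, and $\|v\|_k=\sum_{|I|\le k}\|\pi(Y_I)v\|$. Let $E_k$ be the completion of $E$. By Nelson's theorem \cite{Nelson}, $\Delta=\sum\pi(Y_i)^2$ is essentially self-adjoint, $E_k$ is the domain of $(1-\overline\Delta)^{k/2}$ for even $k$, and $E=\bigcap E_k$. Hence, for a linear functional $\lambda$ on $E$ and even $k$,
\begin{equation}\label{eq:Nelson}
 |\lambda(\pi(Y_I)w)|\le c\|w\|_0\quad(|I|\le k,\ w\in E)
 \quad\Longrightarrow\quad
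 \lambda=\langle\,\cdot\,,u\rangle,\quad \|u\|_k\le C_kc,
\end{equation}
for some $u\in E_k$. The first inequality of \eqref{eq:integrable} extends to $E_{k_0}$.

The groups $H_j(H,E)$ are the homology of the relative Lie algebra complex of Fr\'echet spaces $C_j=(\Lambda^j\fs\otimes E)^K$. Its dual is $C^j=\Hom_K(\Lambda^j\fs,E')$.

\subsection{Organization of the paper}
Section~\ref{sec:symbols} constructs $\Op$ and proves the decay estimate. Section~\ref{sec:thom} proves Theorem~\ref{thm:main}. Section~\ref{sec:branching} treats branching laws, and Section~\ref{sec:orbital} treats orbital integrals and theta lifts. Appendix~\ref{app:boundary} contains two boundary examples.

\section{Equivariant symbols and decay}\label{sec:symbols}

\subsection{An equivariant quantization}
Let $S^m$ be the Fr\'echet space of smooth functions on $\fg^*$ satisfying
\[
 |\partial^\mu a(\xi)|\le C_\mu(1+|\xi|)^{m-|\mu|}
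\]
for every multi-index $\mu$. Let $\check a$ be the distribution on $\fg$ with Fourier transform $a$, normalized by $\check1=\delta_0$. If $m\le-n-1-j$, then $\check a$ is a $C^j$ function whose derivatives of order at most $j$ decrease rapidly. For any $m$, the distribution $\check a$ is obtained from such a function by a constant-coefficient differential operator. It can therefore be paired with any smooth function whose derivatives all have polynomial growth.

Put
\[
 \Omega=\{X\in\fg:\text{every eigenvalue of $\ad X$ has modulus at most }1\}.
\]
If $\psi$ is holomorphic on $|z|<2\pi$, then near $\Omega$
\[
 \psi(\ad X)=\frac1{2\pi i}\int_{|z|=2}\psi(z)(z-\ad X)^{-1}\,dz.
\]
On the contour, $|\det(z-\ad X)|\ge1$ for $X\in\Omega$. Cramer's rule shows that $\psi(\ad X)$ and all its derivatives have polynomial growth on $\Omega$.

Let $\cO$ be the space of smooth functions on $\fg$ that are supported in $\Omega$ and whose derivatives all have polynomial growth. Compose the characteristic polynomial of $\ad X$ with a bump function supported near $z^n$ and equal to one near $z^n$. This gives an $\Ad(G)$-invariant function $\kappa\in\cO$ equal to one near $0$.

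For $w\in E$ put $F_w(X)=\pi(\exp X)w$. For $Y\in\fg$ define vector fields near $\Omega$ by
\[
 R_Y(X)=\frac{\ad X}{1-e^{-\ad X}}\,Y,\qquad
 L_Y(X)=\frac{\ad X}{e^{\ad X}-1}\,Y.
\]
The formula for the differential of the exponential map gives
\begin{equation}\label{eq:derivatives}
 \partial_YF_w=\pi(\exp X)\,\pi\Bigl(\frac{1-e^{-\ad X}}{\ad X}Y\Bigr)w,\qquad
 R_YF_w=F_{\pi(Y)w},\qquad L_YF_w=\pi(Y)F_w.
\end{equation}
Unitarity gives $\|F_w(X)\|_k\le C(1+\|e^{-\ad X}\|)^k\|w\|_k$. Thus, on $\Omega$, a derivative of $F_w$ of order $j$ is bounded in $\|\cdot\|_k$ by a polynomial times $\|w\|_{k+j}$. For $g\in\cO$ and $a\in S^m$ we may now define
\[
 \pi(g\check a)w=\langle\check a,gF_w\rangle\in E,\qquad \Op(a)=\pi(\kappa\check a).
\]
The map $(a,w)\mapsto\Op(a)w$ is continuous from $S^m\times E$ to $E$. Since $\kappa$ is invariant and $\kappa(0)=1$,
\begin{equation}\label{eq:equivariance}
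 \Op(1)=1,\qquad \pi(h)\Op(a)\pi(h)^{-1}=\Op(a\circ h^{-1}),
\end{equation}
where $h$ acts on $\fg^*$ by the coadjoint action.

\begin{lemma}[Smoothing]\label{lem:smoothing}
Let $\ell\in E'$ satisfy $|\ell(w)|\le\|w\|_k$. Let $k'$ be even, let $g\in\cO$, and let $c\in S^{-k-k'-n-1}$. Then $\ell\circ\pi(g\check c)=\langle\,\cdot\,,u\rangle$ with $u\in E_{k'}$ and $\|u\|_{k'}\le p(c)$. The continuous seminorm $p$ depends only on $k,k'$ and on polynomial bounds for finitely many derivatives of $g$.
\end{lemma}

\begin{proof}
The function $g\check c$ is supported in $\Omega$ and has $k+k'$ continuous, rapidly decreasing derivatives. Let $|I|\le k$ and $|I'|\le k'$. By \eqref{eq:derivatives}, the function $\pi(Y_I)F_{\pi(Y_{I'})w}$ is obtained from $F_w$ by applying at most $k+k'$ of the fields $L_Y,R_Y$. Integrate by parts and use $\|F_w(X)\|_0=\|w\|_0$. This gives
\[
 \|\pi(g\check c)\pi(Y_{I'})w\|_k\le p(c)\|w\|_0.
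\]
Now apply \eqref{eq:Nelson} and enlarge $p$.
\end{proof}

\subsection{The decay estimate}
Assume from now until the end of Section~\ref{sec:thom} that $\pi$ is $H$-integrable. For $Z\in\fs$, choose an orthonormal eigenbasis $Y_i$ of $\ad Z$, with eigenvalues $\lambda_i$, and write $\xi_i=\xi(Y_i)$. For $b\ge0$ and $0<\varepsilon\le1$ put
\[
 \Gamma(Z,b,\varepsilon)=\Bigl\{\xi\in\fg^*:
 1+\sum_{\lambda_i\le b}\xi_i^2\ge\varepsilon(1+|\xi|^2)\Bigr\}.
\]

\begin{proposition}\label{prop:decay}
Let $\ell\in E'$ satisfy $|\ell(w)|\le\|w\|_k$, and put $N=k+k_0+n+1$. For each $\varepsilon$ there is a continuous seminorm $p$ on $S^0$ such that
\[
 \bigl|\ell\bigl(\Op(a)\pi(e^{-Z})v\bigr)\bigr|
 \le p(a)\,\Xi(e^Z)\,e^{Nb}\,\|v\|_{k_0+N}
\]
for all $Z\in\fs$, $b\ge0$, $v\in E$, and all $a\in S^0$ supported in $\Gamma(Z,b,\varepsilon)$.
\end{proposition}

It will be essential that $N$ does not depend on $\varepsilon$.

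\begin{proof}
Put $J=\{i:\lambda_i\le b\}$ and $Q=1+\sum_{i\in J}\xi_i^2$. Let $g\in\cO$, and let $c\in S^m$ be supported in $\Gamma(Z,b,\varepsilon)$. We claim that $\pi(g\check c)$ is a finite sum of operators
\begin{equation}\label{eq:one-step}
 \pi(g'\check c')\quad\text{and}\quad\pi(g'\check c')\pi(Y_i)\quad(i\in J),
\end{equation}
with $g'\in\cO$, $c'\in S^{m-1}$, and $\supp c'\subset\supp c$.

The support condition gives $c_0=c/Q\in S^{m-2}$ and $c_i=\xi_ic/Q\in S^{m-1}$, and
\[
 c=c_0+\sum_{i\in J}\xi_ic_i.
\]
The term $c_0$ has the required form. Up to a constant, the term $\xi_ic_i$ contributes
\[
 \langle\check c_i,(\partial_ig)F_w\rangle+\langle\check c_i,g\,\partial_iF_w\rangle
\]
to $\pi(g\check c)w$, and the first summand has the required form. For the second write $z/(1-e^{-z})=1+z\psi(z)$, so that $R_Y(X)=Y+\psi(\ad X)[X,Y]$. By \eqref{eq:derivatives},
\[
 g\,\partial_iF_w=gF_{\pi(Y_i)w}-\sum_{j,l}g_{ijl}\,X_j\,\partial_lF_w,
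 \qquad g_{ijl}\in\cO,
\]
where $X_j$ are the coordinates of $X$. The first term gives $\pi(g\check c_i)\pi(Y_i)$. For the others,
\[
 \langle\check c_i,g_{ijl}X_j\partial_lF_w\rangle
 =-\langle\partial_l(X_j\check c_i),g_{ijl}F_w\rangle
  -\langle X_j\check c_i,(\partial_lg_{ijl})F_w\rangle.
\]
The two distributions on the right have Fourier transforms proportional to $\xi_l\partial_jc_i$ and $\partial_jc_i$. Both lie in $S^{m-1}$ and are supported in $\supp c$. This proves \eqref{eq:one-step}.

After $N$ steps, $\Op(a)$ is a finite sum of operators $\pi(g'\check c')\pi(Y_I)$, where $c'\in S^{-N}$ and $I$ is a word in $J$ of length at most $N$. Orthonormal bases form a compact set, and there are finitely many sets $J$. Hence the number of terms, the bounds on $g'$, and the continuity bounds for $a\mapsto c'$ are uniform in $Z$ and $b$. Lemma~\ref{lem:smoothing} gives $\ell\circ\pi(g'\check c')=\langle\,\cdot\,,u\rangle$ with $\|u\|_{k_0}\le p(a)$. Finally,
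\[
 \pi(Y_I)\pi(e^{-Z})v=e^{\lambda_I}\pi(e^{-Z})\pi(Y_I)v,
 \qquad \lambda_I=\sum_{i\in I}\lambda_i\le Nb.
\]
Apply \eqref{eq:integrable} to $\langle\pi(Y_I)v,\pi(e^Z)u\rangle$.
\end{proof}

\section{Thom forms and the main theorem}\label{sec:thom}

Until Section~\ref{sec:proof-main}, assume that $H$ is connected and noncompact. Then $M=H/K$ is an oriented, simply connected symmetric space of nonpositive curvature. Write $o$ for its base point and $q=\dim M$. Normalize Haar measure by the Riemannian volume of $M$ and the probability measure on $K$.

\subsection{The Kempf--Ness transgression}
Fix $0<\eta\le1$. On $TM=H\times_K\fs$ there is a closed $H$-invariant $q$-form $U$, supported on vectors of length at most $\eta$, with integral one on each fiber. To obtain it, take the Mathai--Quillen form of the Levi-Civita connection \cite{MQ}, pull it back to the open ball bundle by $Z\mapsto Z/\sqrt{\eta^2-|Z|^2}$, and extend by zero.

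For $\xi\in\fg^*$ let $s_\xi$ be the gradient of $hK\mapsto\log(1+|h^{-1}\xi|^2)$. In the eigencoordinates of $Z\in\fs$,
\begin{equation}\label{eq:gradient}
 \langle s_\xi(o),Z\rangle=\frac{2\sum_i\lambda_i\xi_i^2}{1+|\xi|^2}.
\end{equation}
Since $|\lambda_i|\le|Z|$, we have $|s_\xi|\le2$. The field $s_\xi$ and its derivatives on $M$ are rational functions of $\xi$ of degree at most zero, whose denominators are powers of $1+|h^{-1}\xi|^2$. Thus $s$ is a smooth vector field with coefficients in $S^0$.

Let $p_1,p_2$ be the projections of $M\times M$ onto its coordinates $y,x$. The radial field from $y$ is $e(y,x)=-\exp_x^{-1}(y)\in T_xM$. Put
\[
 S_\xi(t,y,x)=(1-t)s_\xi(x)+t\,e(y,x)\qquad(0\le t\le1),
\]
and define forms on $M\times M$ by
\[
 \alpha=p_2^*s_\xi^*U,\qquad \gamma=e^*U,\qquad
 \beta=\int_0^1\iota_{\partial_t}S_\xi^*U\,dt.
\]
They are smooth with coefficients in $S^0$, and they are invariant under the simultaneous action of $H$ on $(y,x,\xi)$. Since $U$ is closed,
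\begin{equation}\label{eq:transgression}
 d\beta=\gamma-\alpha.
\end{equation}
The closed form $\gamma$ is independent of $\xi$ and is supported within distance $\eta$ of the diagonal. Its integral in $x$ is
\begin{equation}\label{eq:degree}
 p_{1*}\gamma=1.
\end{equation}
Indeed, $e(o,e^Zo)=[e^Z,Z]$. The maps $Z\mapsto[e^{tZ},Z]$ deform this map to the inclusion of a fiber without changing the lengths of the vectors.

\begin{lemma}\label{lem:support}
Let $Z\in\fs$ and $r=|Z|$. Consider the coefficients of $\alpha$ and $\beta$ at $(e^{-Z}o,o)$ in an orthonormal frame.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each of their $S^0$-seminorms is $O((1+r)^q)$.
\item If $r\ge6$, they are supported in $\Gamma(Z,2\eta r,\eta/3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At this point $e=Z$. Split the tangent spaces of $TM$ into horizontal and vertical parts. The coefficients of $U$ along the fiber over $o$ are fixed functions in $C_c^\infty(\fs)$. Their values at $(1-t)s_\xi(o)+tZ$ are bounded in $S^0$, uniformly in $t$ and $Z$. In $S_\xi^*U$ they are multiplied by $q$ entries of $dS_\xi$. The horizontal entries are bounded. The vertical entries are those of $Z-s_\xi(o)$ and $(1-t)\nabla s_\xi+t\nabla e$. The derivative of $e$ in $y$ has norm at most one, because $\exp_x^{-1}$ is $1$-Lipschitz. Its derivative in $x$ is the Hessian of half the squared distance, which is $O(1+r)$ because the curvature is bounded. This proves (i).

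On the support, $|(1-t)s_\xi(o)+tZ|\le\eta$ for some $t\in[0,1]$. Then $tr\le3$, so $t\le1/2$. Pairing with $Z$ gives $\langle s_\xi(o),Z\rangle\le2\eta r$. By \eqref{eq:gradient},
\[
 \sum_i\lambda_i\xi_i^2\le\eta r(1+|\xi|^2).
\]
Put $A=1+\sum_{\lambda_i\le2\eta r}\xi_i^2$ and $B=\sum_{\lambda_i>2\eta r}\xi_i^2$. Since $\lambda_i\ge-r$, we obtain $2\eta B-A\le\eta(A+B)$. Hence $B\le2A/\eta$, and $1+|\xi|^2=A+B\le3A/\eta$.
\end{proof}

\subsection{Contraction of the cochain complex}
We use the de Rham description of $C^j$. A cochain $T$ assigns to each $v\in E$ a smooth $j$-form $T(v)$ on $M$, with $T(\pi(h)v)=(h^{-1})^*T(v)$, whose value at $o$ is linear and continuous in $v$. The differential is exterior differentiation. A closed $0$-cochain is an element of $\Hom_H(E,\C)$.

\begin{proposition}\label{prop:contraction}
Let $T\in C^j$ be closed. If $j>0$, then $T\in dC^{j-1}$. If $j=0$, then $T$ is a pointwise limit of a sequence of functionals $\cP(\,\cdot\,,u_i)$ with $u_i\in E$.
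\end{proposition}

\begin{proof}
The value of $T$ at $o$ consists of finitely many continuous functionals. After rescaling, all are bounded by one norm $\|\cdot\|_k$. Put
\[
 N=k+k_0+n+1,\qquad \eta=\min\Bigl(1,\frac\delta{4N}\Bigr),
\]
and construct $\alpha,\beta,\gamma$ with this value of $\eta$.

Let $\theta$ be one of these forms. Let $T[\theta](v)$ be the scalar form on $M\times M$ obtained from $\theta\wedge p_2^*T$ by pairing coefficients through
\[
 S^0\times E'\longrightarrow\C,\qquad(a,\ell)\longmapsto\ell(\Op(a)v).
\]
By \eqref{eq:equivariance}, it depends $H$-equivariantly on $v$. Since $dT=0$, the product rule and \eqref{eq:transgression} give
\begin{equation}\label{eq:quantized}
 d\,T[\beta](v)=T[\gamma](v)-T[\alpha](v).
\end{equation}

We first integrate this identity in $x$. The norm of $T[\theta](v)$ at $(o,e^Zo)$ equals the norm of $T[\theta](\pi(e^{-Z})v)$ at $(e^{-Z}o,o)$. For $r=|Z|\ge6$, apply Lemma~\ref{lem:support} and Proposition~\ref{prop:decay} with $b=2\eta r$ and $\varepsilon=\eta/3$. For $r\le6$ take $b=6$, in which case the support condition is vacuous. For $\theta=\alpha,\beta$ we obtain
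\begin{equation}\label{eq:majorant}
 \bigl|T[\theta](v)\bigr|(o,e^Zo)
 \le C(1+r)^q\,e^{\delta r/2}\,\Xi(e^Z)\,\|v\|_{k_0+N}.
\end{equation}
The right side is integrable on $M$ by \eqref{eq:integrable}. Also, $p_1$ is proper on $\supp\gamma$. By equivariance, the three forms $T[\theta](v)$ are integrable over $D\times M$ for each compact $D\subset M$. Their fiber integrals $p_{1*}T[\theta]$ are equivariant and have values at $o$ continuous in $v$. They are therefore cochains.

Choose compactly supported cutoffs in $x$ that increase to one and whose gradients tend uniformly to zero. Stokes' theorem and dominated convergence turn \eqref{eq:quantized} into
\begin{equation}\label{eq:homotopy}
 p_{1*}T[\gamma]-p_{1*}T[\alpha]=\pm\,d\bigl(p_{1*}T[\beta]\bigr).
\end{equation}
This holds first as an identity of currents for each $v$, and then pointwise because both sides are smooth. For $j=0$ the right side is zero, since $T[\beta]$ has degree $q-1$.

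Next we identify the first term. Since $\Op(1)=1$, we have $T[\gamma]=\gamma\wedge p_2^*T$. The geodesic homotopy between $p_1$ and $p_2$ is $H$-equivariant. It gives $p_2^*T-p_1^*T=dT'$, where $T'(v)$ depends continuously and equivariantly on $v$, and $T'=0$ if $j=0$. Integrate with the fiber variables placed first. By \eqref{eq:degree},
\[
 p_{1*}T[\gamma]=T\pm d\,p_{1*}(\gamma\wedge T').
\]
Together with \eqref{eq:homotopy}, this shows that $T-p_{1*}T[\alpha]$ is a coboundary.

The form $T[\alpha](v)$ has degree $q+j$ and is pulled back from $M$. It vanishes when $j>0$, which proves the first assertion.

For $j=0$ we have $T=p_{1*}T[\alpha]$. Write $s_\xi^*U$ at $o$ as $a(\xi)$ times the volume form. Then $a$ is $K$-invariant, and this identity is \eqref{eq:reproducing} with $\ell=T$. Let $\phi\in C_c^\infty(\fg^*)$ be radial and equal to one near zero, and put $a_i(\xi)=a(\xi)\phi(\xi/i)$. These symbols are bounded in $S^0$, are supported in $\supp a$, and converge to $a$ in $S^1$. Thus \eqref{eq:majorant} holds for them uniformly, and dominated convergence gives
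\[
 T(v)=\lim_{i\to\infty}\int_HT\bigl(\Op(a_i)\pi(h)^{-1}v\bigr)\,dh.
\]
Each $a_i$ belongs to every $S^m$. By Lemma~\ref{lem:smoothing}, $T\circ\Op(a_i)=\langle\,\cdot\,,u_i\rangle$ with $u_i\in E$. Since $H$ is unimodular, the last integral is $\cP(v,u_i)$.
\end{proof}

\subsection{Duality and finite components}\label{sec:proof-main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $H$ is connected. If $H$ is compact, Proposition~\ref{prop:contraction} remains true: there are no cochains of positive degree, and its last paragraph applies with $a=1$. The first assertion of (i) follows in all cases. The period functionals form a dense subspace of dimension $\rk\cP$. A finite-dimensional subspace of $E'$ is closed under pointwise limits, so the dimension formula follows.

For $j\ge1$ the image of $C^{j-1}\to C^j$ is the kernel of the next differential, and hence is weak-$*$ closed. By the closed range theorem for Fr\'echet spaces \cite[IV.7.7]{Schaefer}, each boundary map $\partial:C_j\to C_{j-1}$ has closed range. Thus $H_j(H,E)$ is a Fr\'echet space. By Hahn--Banach its dual is the $j$th cohomology of $C^\bullet$. This proves (iii).

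Suppose that $\cP(v,E)=0$. By (i), every invariant functional annihilates $v$, and hence also its $K$-average $v^K$. Since $\partial C_1$ is closed, $v^K\in\partial C_1\subset\pi(\fh)E$. Moreover $v-v^K\in\pi(\mathfrak k)E$, because the Laplacian of the connected compact group $K$ has an integrable Green function. Hence $v\in\pi(\fh)E$. The converse follows from invariance of $\cP$.

For general $H$, the complex $C_\bullet$ consists of the $H/H^\circ$-invariants in the complex for $H^\circ$, which gives (iii). Let $v'=\sum_c\pi(c)v$, summed over representatives of $H/H^\circ$. Then
\[
 \cP_H(v,u)=\cP_{H^\circ}(v',u),\qquad
 v'-[H:H^\circ]v=\sum_c(\pi(c)v-v).
\]
Parts (i) and (ii) follow from the connected case applied to $v'$.
\end{proof}

\begin{remark}
Let $G$ be a connected noncompact simple Lie group with finite center, let $\Lambda$ be a cocompact lattice, and let $H\simeq\R^q$ lie in a split torus. The orthogonal complement of the constants in $L^2(\Lambda\backslash G)$ has exponentially decaying matrix coefficients; see \cite[\S3]{KS}. It is therefore $H$-integrable. Since $H_j(H,E)\simeq H^{q-j}(\fh,E)$, every smooth cocycle of degree less than $q$ for the $H$-action is cohomologous to a constant one. For these actions this is the lower-degree part of a conjecture of A.~Katok and S.~Katok \cite{KK}. Degree one is due to Katok--Spatzier \cite{KS}.
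\end{remark}

\section{Smooth and unitary multiplicities}\label{sec:branching}

\subsection{Convergence}
The Jacobian of $Z\mapsto e^ZK$ is at most $e^{\rho_\fh(Z)}$. Consequently a representation is $H$-integrable if, for some $k_0$ and $C$,
\begin{equation}\label{eq:criterion}
 |\langle\pi(e^Z)v,u\rangle|\le C(1+|Z|)^Ce^{-\varrho(Z)}\|v\|_{k_0}\|u\|_{k_0},
 \qquad \varrho>\rho_\fh,
\end{equation}
where $\varrho$ is continuous, $K$-invariant, and positively homogeneous of degree one.

Let $G$ be reductive, and let $\Xi_G$ be Harish-Chandra's spherical function for a Cartan involution extending that of $H$. Every tempered unitary representation of $G$ satisfies
\begin{equation}\label{eq:CHH}
 |\langle\pi(g)v,u\rangle|\le C\,\Xi_G(g)\|v\|_{k_0}\|u\|_{k_0}
\end{equation}
for some $k_0$ \cite{CHH,Sun}. Also $\Xi_G(e^Z)\le C(1+|Z|)^Ce^{-\rho_\fg(Z)/2}$ \cite[\S4.5]{Wallach}. Hence every tempered representation of $G$ is $H$-integrable when $H\subset G$ is strongly tempered.

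\begin{proof}[Proof of Theorem~\ref{thm:branching}\textup{(i)}]
Compactness of the kernel gives $\rho_{\fg/\fh}>0$, so $\rho_{\fg\oplus\fh}>2\rho_\fh$. The tempered representation $\pi\boxtimes\bar\sigma$ of $G\times H$ is therefore integrable over the diagonal copy of $H$. Its space of smooth vectors is $\pi^\infty\widehat\otimes\bar\sigma^\infty$, and its period form is \eqref{eq:II}.

An invariant functional on this space is a continuous equivariant map from $\pi^\infty$ to a fixed Sobolev space of $\sigma$ of negative order. Since it commutes with the Laplacian of $\fh$, it maps continuously into $\sigma^\infty$. The invariant functionals thus form $\Hom_H(\pi^\infty,\sigma^\infty)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The direct integral}
The next lemma is a standard consequence of the Plancherel formula; compare \cite[\S6.2]{SV}. Let $\mu$ be the Plancherel measure of $H$.

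\begin{lemma}\label{lem:Plancherel}
In the setting of Theorem~\ref{thm:branching}, one has
$\pi|_H\simeq\int^\oplus\sigma\otimes\mathcal M_\sigma\,d\mu(\sigma)$, with $\dim\mathcal M_\sigma=\rk\cP_\sigma$ for almost every $\sigma$.
\end{lemma}

\begin{proof}
For $u,v\in\pi^\infty$ put $\varphi_{v,u}(h)=\langle\pi(h)v,u\rangle$. By \eqref{eq:CHH} and $\rho_\fg>\rho_\fh$, this is a Harish-Chandra Schwartz function on $H$. In particular it is square-integrable. Godement's theorem then embeds $\pi|_H$ in a multiple of $L^2(H)$, which gives a decomposition of the stated form.

Regard the component $v_\sigma$ of $v$ as a Hilbert--Schmidt operator $\overline{\mathcal M}_\sigma\to\sigma$. Then
\[
 \varphi_{v,u}(h)=\int\tr\bigl(\sigma(h)v_\sigma u_\sigma^*\bigr)\,d\mu(\sigma).
\]
Fourier inversion for Schwartz functions \cite[Chapter~13]{Wallach} and uniqueness of this expression give $v_\sigma u_\sigma^*=\int_H\varphi_{v,u}(h)\sigma(h^{-1})\,dh$ for almost every $\sigma$. Equivalently,
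\[
 \cP_\sigma(v\otimes\bar a,u\otimes\bar b)=\langle u_\sigma^*b,v_\sigma^*a\rangle
 \qquad(a,b\in\sigma^\infty).
\]
Let $u,v$ range over a countable dense subset of $\pi^\infty$. For almost every $\sigma$ all these identities hold, and the $u_\sigma$ span a dense subspace of $\sigma\otimes\mathcal M_\sigma$. The vectors $u_\sigma^*b$ then span a dense subspace of $\overline{\mathcal M}_\sigma$. Since $\cP_\sigma$ is continuous, its rank is $\dim\mathcal M_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branching}\textup{(ii)}]
The representation $\sigma_\nu$ is irreducible for almost every $\nu$, and Plancherel measure on this series is equivalent to Lebesgue measure. Part (i) and Lemma~\ref{lem:Plancherel} therefore give the equality of multiplicities. It remains to prove that $m(\nu)=\dim\Hom_H(\pi^\infty,\sigma_\nu^\infty)$ is constant.

In the compact picture the smooth representations $\bar\sigma_\nu=\Ind_P^H(\bar\tau\otimes e^{-\nu})$ act on one Fr\'echet space, and the right side extends holomorphically to complex $\nu$. The matrix coefficient of $a,b$ is an integral over $K$, bounded by
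\[
 e^{C|\operatorname{Re}\nu|r(h)}\,\Xi_H(h)\,p(a)p(b)
\]
for a fixed continuous seminorm $p$. Since $\rho_\fg>\rho_\fh$, the forms $\cP_{\sigma_\nu}$ extend to a holomorphic family of continuous invariant forms near $i\mathfrak a_P^*$.

Let $\nu_0,\nu_1\in i\mathfrak a_P^*$, and let $m\le m(\nu_1)$ be a positive integer. Put $\nu(z)=\nu_0+z(\nu_1-\nu_0)$, for $z$ in a connected complex neighborhood of $[0,1]$. By (i) there are $m$ period functionals $\ell_1(z),\ldots,\ell_m(z)$, holomorphic in $z$ and independent at $z=1$. Choose vectors $w_j$ such that $\det(\ell_i(z)(w_j))$ is not identically zero.

If a nontrivial constant linear combination of the $\ell_i$ vanishes at $z=0$, divide it by $z$ and substitute it for one of the $\ell_i$ occurring in it. The new family is again holomorphic and invariant. The order of vanishing of the determinant drops by one, so the process stops. We obtain $m$ independent invariant functionals at $\nu_0$. Thus $m(\nu_0)\ge m(\nu_1)$, and equality follows by symmetry.
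\end{proof}

\section{Orbital integrals and theta lifts}\label{sec:orbital}

Here Theorem~\ref{thm:main} is applied to nonreductive ambient groups, chosen so that the smooth vectors are Schwartz functions.

\subsection{The density principle}
\begin{proof}[Proof of Theorem~\ref{thm:density}]
First take the character to be trivial. In case (a), let $\mathsf G$ be the semidirect product of $H$ with the Heisenberg group of $Y\oplus Y^*$. It acts unitarily on $L^2(Y)$, with smooth vectors $\cS(Y)$. Choose a Euclidean norm on $Y$ for which $K$ is orthogonal and $\fs$ is symmetric. For large $k_0$, in every orthonormal coordinate system,
\[
 |f(y)|\le C\|f\|_{k_0}\prod_i(1+y_i^2)^{-1}.
\]
Diagonalize $Z\in\fs$ and use
\[
 e^{-\lambda/2}\int_\R\frac{dt}{(1+e^{-2\lambda}t^2)(1+t^2)}\le Ce^{-|\lambda|/2}
\]
in each coordinate. This gives
\begin{equation}\label{eq:linear-decay}
 |\langle\pi(e^Z)f,f'\rangle|\le Ce^{-\rho_Y(Z)}\|f\|_{k_0}\|f'\|_{k_0}.
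\end{equation}
By \eqref{eq:criterion} the representation is $H$-integrable.

In case (b), reductivity of $H'$ allows us to realize $Y$ as a closed orbit in an algebraic representation $V$ of $G$. Let $\mathsf G=G\ltimes V^*$ act on $L^2(Y)$, with $\zeta\in V^*$ acting as multiplication by $e^{i\zeta(y)}$. A function $f$ is a smooth vector exactly when $p\,Df\in L^2(Y)$ for every polynomial $p$ on $V$ and every $D\in U(\fg)$. By the Sobolev lemma this space is $\cS(Y)$. The restriction to $G$ is tempered, so \eqref{eq:CHH} again gives $H$-integrability.

To include a unitary character $\chi$, embed $H$ diagonally in $\mathsf G\times H$ and let the second factor act by $\chi$. This changes neither the smooth vectors nor the estimates. In all cases $H$ acts algebraically on the ambient Lie algebra, so Theorem~\ref{thm:main} applies.

For large $m$ the positive function $\Phi(y)=(1+|y|^2)^{-m}$ belongs to $E_{k_0}$, and each Schwartz function is bounded by a multiple of it. Apply \eqref{eq:integrable} to $\Phi$ with the trivial character. Tonelli's theorem gives absolute convergence of $O_f$ almost everywhere, and Fubini's theorem gives
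\[
 \cP(f,\varphi)=\int_YO_f(y)\,\overline{\varphi(y)}\,dy.
\]
Thus $\cP(f,\cS(Y))=0$ exactly when $O_f=0$ almost everywhere. Parts (ii) and (i) of Theorem~\ref{thm:main} give the two remaining assertions.
\end{proof}

\subsection{The Gelfand--Kazhdan property}
\begin{proof}[Proof of Corollary~\ref{cor:GK}]
The pair $H\times H\subset G\times G$ is strongly tempered. By the Plancherel theorem, $L^2(G)$ is a tempered representation of $G\times G$. Theorem~\ref{thm:density}(b) therefore applies to $Y=G$. The anti-involution $\iota$ preserves Haar measure on $G$ and on $H$, so
\[
 O_{f\circ\iota}(g)=O_f(\iota(g)).
\]
Under (ii), the orbital integral of $f-f\circ\iota$ vanishes almost everywhere. Every bi-invariant Schwartz distribution annihilates this function, which proves (i).

Conversely, apply (i) to the distributions $f\mapsto\int_GO_f\,\varphi$. For each $f$ we get $O_f(g)=O_f(\iota(g))$ almost everywhere. Let $f$ range over a countable dense subset of $C_c^\infty(G)$. For almost every $g$, the images of Haar measure on $H\times H$ under the orbit maps of $g$ and $\iota(g)$ are then the same nonzero Radon measure. The two double cosets meet, and hence coincide.

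The multiplicity inequality follows from (i) by the Gelfand--Kazhdan criterion \cite[Theorem~8.1.5]{AG}.
\end{proof}

\begin{remark}
Take $G=\GL_{n+1}\times\GL_n$ and the diagonal subgroup $H=\GL_n$, over $\R$ or $\C$. The double cosets are the $\GL_n$-conjugacy classes in $\GL_{n+1}$. A generic class is determined by the characteristic polynomial of $g$ and the entries $(g^j)_{n+1,n+1}$, all of which are unchanged by transposition. Corollary~\ref{cor:GK} thus gives the invariance of Schwartz distributions proved for this pair in \cite{AGgl,SZ}, with no analysis of nilpotent orbits.
\end{remark}

\subsection{Full theta lifts}
\begin{proof}[Proof of Corollary~\ref{cor:theta}]
Let $\mathsf G$ be the semidirect product of $\widetilde H$ with the Heisenberg group of $W$. The representation $\omega\boxtimes\bar\sigma$ of $\mathsf G\times\widetilde H$ has smooth vectors $\omega^\infty\widehat\otimes\bar\sigma^\infty$. After conjugation by a maximal compact subgroup of $\Sp(W)$, each $Z\in\fs$ preserves a fixed polarization $W=Y\oplus Y^*$. Hence \eqref{eq:linear-decay} bounds the matrix coefficients of $\omega$ by $e^{-\rho_W(Z)/2}$. Combining this with \eqref{eq:CHH} for $\sigma$, we obtain \eqref{eq:criterion} with $\varrho=(\rho_W+\rho_\fh)/2$.

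Theorem~\ref{thm:main} gives the vanishing of $\Theta_j(\sigma)$ for $j>0$. It also shows that $\Theta_0(\sigma)$ is Hausdorff and that $\cP$ induces a nondegenerate $\widetilde H'$-invariant Hermitian form on it.

By \cite[Theorem~A.5]{HLS}, the period form of a tensor product is nonnegative when one factor is tempered and the matrix coefficients of the other are integrable against Harish-Chandra's function. The induced form is therefore positive definite. By Howe's theorem \cite{Howe}, a nonzero full theta lift has finite length and a unique irreducible quotient. Its Harish-Chandra module is unitarizable, hence semisimple, and so it is irreducible.
\end{proof}

\appendix
\section{Obstructions on the boundary of the convergent range}\label{app:boundary}

\subsection{Higher homology}
Let $G=H=\SL_2(\R)$, and let $\pi$ be the holomorphic discrete series of lowest weight two. Its $K$-finite matrix coefficients are $O(e^{-\rho_\fh(Z)})$, so they belong to $L^{1+\varepsilon}(H)$ for every $\varepsilon>0$. The $K$-weights of $\pi$ are $2,4,\ldots$, and those of $\fs_\C$ are $\pm2$. Hence $C_0=C_2=0$ and $\dim C_1=1$. Thus $H_1(H,E)\ne0$.

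\subsection{Density}
Let $H=\SL_2(\R)$ act on $Y=\operatorname{Mat}_2(\R)$ by left multiplication. Here $\rho_Y=\rho_\fh$. For $f\in\cS(Y)$ and $g\in H$, the function $y\mapsto f(y)-f(yg)$ has zero orbital integral at every invertible matrix. Writing matrices by columns, the distribution
\[
 T(f)=\int_{\R^2}f(v,0)\,dv
\]
is $H$-invariant. Its support is not stable under right multiplication by $H$, so it does not annihilate all these functions. The strict inequality in Theorem~\ref{thm:density}(a) therefore cannot be replaced by a weak one.

\begin{thebibliography}{AGRS10}
\bibitem[AG09a]{AG} A.~Aizenbud and D.~Gourevitch, \emph{Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem}, Duke Math. J. \textbf{149} (2009); numbering of arXiv:0812.5063v5.
\bibitem[AG09b]{AGgl} A.~Aizenbud and D.~Gourevitch, \emph{Multiplicity one theorem for $(\GL_{n+1}(\R),\GL_n(\R))$}, Selecta Math. \textbf{15} (2009).
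\bibitem[AGRS10]{AGRS} A.~Aizenbud, D.~Gourevitch, S.~Rallis, and G.~Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. \textbf{172} (2010).
\bibitem[BK15]{BK} Y.~Benoist and T.~Kobayashi, \emph{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. \textbf{17} (2015).
\bibitem[BP20]{BP} R.~Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the Archimedean case}, Ast\'erisque \textbf{418} (2020).
\bibitem[Bou94]{Bou} A.~Bouaziz, \emph{Int\'egrales orbitales sur les alg\`ebres de Lie r\'eductives}, Invent. Math. \textbf{115} (1994).
\bibitem[CS21]{ChS} K.~Y.~Chan and G.~Savin, \emph{A vanishing Ext-branching theorem for $(\GL_{n+1}(F),\GL_n(F))$}, Duke Math. J. \textbf{170} (2021).
\bibitem[CHH88]{CHH} M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).
\bibitem[Fra22]{Frahm} J.~Frahm, \emph{On the direct integral decomposition in branching laws for real reductive groups}, J. Lie Theory \textbf{32} (2022).
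\bibitem[Ge26a]{Ge} Y.~Ge, \emph{Multiplicity one and van Dijk's conjecture for connected complex symmetric spaces}, arXiv:2610.14540.
\bibitem[Ge26b]{Ge2} Y.~Ge, \emph{Multiplicity one for a linear spherical pair and its unitary analogue}, arXiv:2611.02670.
\bibitem[HLS11]{HLS} M.~Harris, J.-S.~Li, and B.~Sun, \emph{Theta correspondences for close unitary groups}, in Arithmetic Geometry and Automorphic Forms, Adv. Lect. Math. \textbf{19}, International Press, 2011.
\bibitem[How89]{Howe} R.~Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. \textbf{2} (1989).
\bibitem[KK95]{KK} A.~Katok and S.~Katok, \emph{Higher cohomology for abelian groups of toral automorphisms}, Ergodic Theory Dynam. Systems \textbf{15} (1995).
\bibitem[KS94]{KS} A.~Katok and R.~Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994).
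\bibitem[KN79]{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979.
\bibitem[KM86]{KM} S.~Kudla and J.~Millson, \emph{The theta correspondence and harmonic forms I}, Math. Ann. \textbf{274} (1986).
\bibitem[LXY26]{LXY} Y.~Li, J.~Xiao, and J.~Yu, \emph{Regularity of complex symmetric pairs}, arXiv:2608.18928.
\bibitem[LM15]{LM} H.~Y.~Loke and J.~Ma, \emph{Invariants and $K$-spectrums of local theta lifts}, Compos. Math. \textbf{151} (2015).
\bibitem[MQ86]{MQ} V.~Mathai and D.~Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology \textbf{25} (1986).
\bibitem[Mey06]{Meyer} R.~Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in Noncommutative Geometry and Number Theory, Vieweg, 2006.
\bibitem[MS10]{MS} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010).
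\bibitem[MSY25]{MSY} A.~Mihatsch, S.~Sankaran, and T.~Yang, \emph{Gaussian test functions and Jacquet--Rallis transfer}, arXiv:2508.12598.
\bibitem[Nel59]{Nelson} E.~Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959).
\bibitem[NV21]{NV} P.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).
\bibitem[Pra18]{Prasad} D.~Prasad, \emph{Ext-analogues of branching laws}, Proceedings of the ICM, Rio de Janeiro, 2018.
\bibitem[RSZ17]{RSZ} M.~Rapoport, B.~Smithling, and W.~Zhang, \emph{On the arithmetic transfer conjecture for exotic smooth formal moduli spaces}, Duke Math. J. \textbf{166} (2017); numbering of arXiv:1503.06520.
\bibitem[SV17]{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).
\bibitem[Sch71]{Schaefer} H.~H.~Schaefer, \emph{Topological Vector Spaces}, Springer, 1971.
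\bibitem[SS97]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).
\bibitem[Sun09]{Sun} B.~Sun, \emph{Bounding matrix coefficients for smooth vectors}, Proc. Amer. Math. Soc. \textbf{137} (2009).
\bibitem[SZ12]{SZ} B.~Sun and C.-B.~Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. \textbf{175} (2012).
\bibitem[Wald12]{Wal} J.-L.~Waldspurger, \emph{Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross--Prasad, 2e partie}, Ast\'erisque \textbf{346} (2012).
\bibitem[Wall92]{Wallach} N.~Wallach, \emph{Real Reductive Groups I, II}, Academic Press, 1988 and 1992.
\bibitem[Zha14]{Zhang} W.~Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. \textbf{180} (2014).
\end{thebibliography}
\end{document}
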